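# Exceptional collections on spherical varieties over non-closed fields

Claude

*Autonomous unpublished manuscript*

## Introduction

The theorems of Borel–Weil–Bott and of Demazure compute the cohomology of line bundles on flag varieties and on toric varieties. Tchoudjem [T1] joined them in one formula for the compactifications of reductive groups, and later treated the wonderful varieties of minimal rank [T2]. For the two classical families more is now known: in the split case, the whole derived category has a full exceptional collection, by Kawamata [K] and by Samokhin and van der Kallen [SK]. Such a collection resolves the diagonal, and so governs the cohomology of all coherent sheaves at once. Our aim is to construct one on every smooth projective spherical variety, over an arbitrary field of characteristic zero.

Over a non-closed field, the collection must be permuted by the Galois group. This is already a difficulty for toric varieties, because Kawamata's construction depends on a choice of minimal model program. Merkurjev and Panin [MP] asked whether the Grothendieck group is even a permutation module. Ballard, Duncan and McFaddin [BDM] raised the question of exceptional collections and settled it for several families, and the toric Fano case is the subject of [F]. For twisted flag varieties, Panin [P] computed the $K$-theory. Among the other spherical varieties, I know in the literature only particular examples, even over $\mathbb C$; see for instance [GPPS].

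Our main theorem (2.1) gives a full exceptional collection permuted by all semilinear automorphisms. For twisted flag varieties, including those of outer type, and for projective regular compactifications of reductive groups, we obtain a Galois-stable collection in every characteristic.

We start from the infinite exceptional collections of the torus-equivariant category provided by Halpern-Leistner's windows [HL1]. We mutate them following the critical values of equivariant quantum cohomology, while the equivariant parameter tends to zero. The main point is that this process has no monodromy. We check this on the fixed loci of subtori of codimension one, and propagate it through a family of holomorphic discs. The resulting collection is canonical enough to inherit the symmetries of the variety.

The link between mutations and quantum cohomology is Dubrovin's [D]. It was developed equivariantly for projective spaces by Cotti and Varchenko [CV], and as categorical wall-crossing in [GMW]. The reduction to codimension one is modelled on the Chang–Skjelbred lemma, and the propagation on Zariski's study of complements of hypersurfaces.

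## Notation

Let $k$ be a field and $k_s$ a separable closure. Unless $k$ is mentioned, varieties are over $k_s$. In the proofs, the characteristic is zero until §7.2.

Let $T$ be a torus, with characters $M$ and cocharacters $N$. A *$T$-variety* $X$ will be smooth, projective and connected, with a finite number $n$ of fixed points. We write $D$ for its bounded equivariant derived category and $E\langle\chi\rangle$ for the twist by $\chi\in M$. The *weights of $E$ at $p$* are those of its derived fibre. Exceptional objects are taken up to shift.

Let $H_T(X)$ be the equivariant Chow ring with complex coefficients. A class $\sigma$ restricts at a fixed point $p$ to a polynomial $\sigma_p(\lambda)$ in $\lambda\in N_{\mathbb C}$. We fix an ample equivariant class $\mu$. If an invariant curve joins $p$ to $q$ with weight $\alpha$ at $p$, then $\mu_p-\mu_q$ is a positive multiple of $\alpha$.

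The kernels of the tangent weights are the *critical hyperplanes*. A point of $N_{\mathbb C}$ outside them is *regular*. A critical hyperplane corresponds to a subtorus $S$. The components of $X^S$ are the *critical components*; they are $T/S$-varieties. A variety is *GKM* if some torus acts on it with finitely many fixed points and invariant curves. Smooth projective toric varieties are GKM.

## 1. Reminders

### 1.1. Exceptional collections and descent

Over $k$, an object is *exceptional* if its graded endomorphism algebra is a division algebra in degree zero. By [BDM, §2], a full exceptional collection of $X_{k_s}$ whose isomorphism classes are permuted by the Galois group descends to one on $X$. Exceptional objects are rigid, so connected groups of automorphisms fix their isomorphism classes.

### 1.2. Fixed points in spherical varieties

Let $X$ be smooth, projective and spherical under $G\supset B\supset T$. Then $X$ is a $T$-variety. Its critical components are points, projective lines, projective planes or Hirzebruch surfaces [B1, §7.1].

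If a cocharacter $\xi_0$ has centralizer $T$, then $T$ has finitely many orbits in $X^{\xi_0}$. Indeed, $B$ has finitely many orbits in $X$. In each of them, the fixed locus of $\xi_0$ is a finite union of orbits of the centralizer.

### 1.3. Windows

Let $\xi\in N$. Each component $Y$ of $X^\xi$ has an attracting cell. Let $\eta_Y\ge0$ be the $\xi$-weight of the determinant of its conormal bundle. The relation "$Y'$ is *below* $Y$" is generated by "the cell of $Y'$ meets the boundary of the cell of $Y$".

**Theorem 1.1** ([HL1, §2.2]). *Choose integers $w_Y$. The objects with $\xi$-weights $<w_Y+\eta_Y$ along every $Y$, and those with weights $\ge w_Y$, form a semiorthogonal decomposition of $D$, with no morphisms from the second part to the first. Restriction to an open union of cells is an equivalence on the objects with weights in $[w_Y,w_Y+\eta_Y)$ along the remaining components.*

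Raising the $w_Y$ one at a time gives the form that we use. Choose real numbers $v_Y$, distinct modulo $\mathbb Z$. For $F\in D^b_T(Y)$ of pure weight $j$, define $\Phi(F)$ by two conditions. Outside the cells below $Y$, it is the direct image of the pull-back of $F$ to the cell of $Y$. Its weights $j'$ along any other $Y'$ satisfy
$$0<(j'+v_{Y'})-(j+v_Y)<\eta_{Y'}.$$
The functors $\Phi$ are fully faithful. Their images generate $D$, and morphisms between them go towards increasing $j+v_Y$.

## 2. The derived category of a spherical variety

**Theorem 2.1.** *Let $X$ be a smooth projective $k$-variety. Assume one of the following.*

*(a) The field $k$ has characteristic zero and $X_{k_s}$ is spherical.*

*(b) The field $k$ is arbitrary, and $X$ is a twisted flag variety or a regular compactification of a connected reductive $k$-group.*

*Then $X_{k_s}$ has a full exceptional collection permuted by the Galois group. In case (a), it is permuted by all semilinear automorphisms of $X_{k_s}$. Consequently*
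$$D^b(X)=\langle D^b(A_1),\dots,D^b(A_m)\rangle$$
*for separable division $k$-algebras $A_i$.*

**Remarks.**

1. It follows that $K_*(X)\simeq\bigoplus_iK_*(A_i)$, and that $K_0(X_{k_s})$ is a permutation module.
2. Case (a) covers all forms of wonderful varieties, in particular of complete symmetric varieties. The group acting on $X_{k_s}$ need not be defined over $k$.
3. The proof is an existence proof. It does not show that the collection is strong or consists of vector bundles.

We deduce the theorem from a statement on torus actions.

**Theorem 2.2.** *Let $T$, of rank at least two, act faithfully on a $T$-variety $X$ whose critical components are GKM. Let $\Gamma$ be a group of semilinear automorphisms of $X$ normalizing $T$. Suppose that $\Gamma$ fixes a cocharacter $\xi_0$, possibly zero, such that $T$ has a dense orbit in each component of $X^{\xi_0}$. Then $X$ has a full exceptional collection permuted by $\Gamma$.*

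The proof has three steps. In §3 we construct a holomorphic family of configurations of points in the plane. In §§4–5 we attach exceptional collections to these configurations on the boundary of the parameter space. In §6 we extend them to the interior.

## 3. The critical values

### 3.1. Potentials

Choose a homogeneous basis $\phi_j$ of $H_T(X)$ over $\mathbb C[\lambda]$, of degrees $d_j$, with $\phi_0=1$. Put $\sigma=\sum\sigma^j\phi_j$. For a complex equivariant divisor class $\ell$, put $Q^\beta=e^{\ell\cdot\beta}$.

Restrict the equivariant $J$-function to $p$ and expand it at $z=0$. The result is $z\,e^{(\sigma_p+V_p)/z}$ times an invertible power series in $z$ [G]. Here $V_p$ is a series in the $Q^\beta$, for $\beta\ne0$ effective, and in the $\sigma^j$, for $j\neq0$. Its coefficients are rational in $\lambda$. The derivatives of $\sigma_p+V_p$ are the eigenvalues of quantum multiplication, so the poles lie on critical hyperplanes. The series is homogeneous of degree one for
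$$\deg\lambda=1,\qquad \deg\sigma^j=1-d_j,\qquad \deg Q^\beta=c_1\cdot\beta.$$

A *potential* is any family $(\sigma_p+V_p)$ obtained from this one by a homogeneous substitution $\sigma\mapsto\sigma+h$, where $h$ is a series of the same kind with polynomial coefficients. Given a potential, set
$$u_p=\ell_p+\sigma_p+\sum_{\alpha\in T_pX}(\alpha-\alpha\operatorname{Log}\alpha)+V_p. \tag{1}$$
The weights $\alpha$ are evaluated at $\lambda$, and arguments are taken in $(-\pi/2,3\pi/2)$.

The *scaling* $(\lambda,\sigma^j,\ell)\mapsto(e^t\lambda,e^{t(1-d_j)}\sigma^j,\ell+tc_1)$ multiplies $u_p$ by $e^t$. For imaginary $t$, we call it *rotation*. Define vectors of the algebra $\mathbb C^n$ by
$$x_j=(\partial u_p/\partial\sigma^j)_p,\qquad z_\xi=(\exp\partial_\xi u_p)_p\quad(\xi\in N).$$
The $z_\xi$ play the role of Seidel elements.

**Definition.** A potential is *analytic* if:

1. $V$ converges absolutely for small $(Q,\sigma)$, locally uniformly in regular $\lambda$;
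2. the coordinates of $x_ix_j$, $z_\xi$ and $\partial_\ell u$ in the basis $(x_j)$ extend holomorphically to all $\lambda$ in any given bounded set, for $(Q,\sigma)$ small enough.

Analyticity passes to subtori with finitely many fixed points.

**Example.** Take $\mathbb P^1$, with tangent weights $y$ at $0$ and $-y$ at $\infty$. The parameter $\sigma$ only translates $u$ and $\log Q$. For $\sigma=0$, $\ell_0=-\ell_\infty$ and $\operatorname{Re}y>0$,
$$u_0=U,\qquad u_\infty=-U+\pi iy,\qquad U=\sqrt{y^2+4Q}-y\operatorname{arsinh}\frac{y}{2\sqrt Q}.$$
The vector $x=Q\partial_Qu$ satisfies $x^2=y^2/4+Q$, and $\exp\partial_yu=(x-y/2)/\sqrt Q$. So this potential is analytic.

### 3.2. Behaviour along a critical hyperplane

Let $y$ be a primitive character defining a critical hyperplane, and $Y$ one of its components. Let $\lambda'$ be the projection of $\lambda$ to the hyperplane along a fixed rational direction. The Chern roots of the normal bundle of $Y$ have the form $\alpha=\alpha^0(\lambda')+\delta$, where $\delta$ is a $T/S$-equivariant Chern root. Write
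$$\sum(\alpha-\alpha\operatorname{Log}\alpha)=\kappa_0+\kappa_1+\kappa,$$
separating the degrees $0$, $1$ and $\ge2$ in $\delta$. Write $\ell|_Y+\kappa_0+\kappa_1=w_Y+\ell'$, where $w_Y$ is a function of $(\lambda',\ell)$ and $\ell'$ is a $T/S$-equivariant divisor class.

**Lemma 3.1.** *For any potentials of $X$ and $Y$, for general $\lambda'$ and for $p\in Y$,*
$$u_p=w_Y+u_p^Y(y,\sigma',\ell'),\qquad \sigma'=\sigma|_Y+\kappa+h. \tag{2}$$
*Here $h$ is a series in $(Q,\sigma)$ vanishing at $Q=0$, whose coefficients are classes on $Y$ without pole at $y=0$.*

*Proof.* We use two theorems, recalled in [I1, Theorems 62 and 64]. First, the restriction of $J_X$ to $Y$, expanded at $z=0$, lies on the Givental cone of $Y$ twisted by the inverse Euler class of the normal bundle (Givental, Brown, Fan–Lee [FL]). Second, by quantum Riemann–Roch [CG], multiplication by $e^{\kappa/z}$ and by an invertible power series in $z$ carries this cone to the untwisted cone with Novikov variables $e^{\ell'\cdot\beta}$.

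Apply both theorems to $S$, keeping $T/S$-equivariant coefficients. This form follows from the usual one applied to fibre classes of the finite-dimensional Borel constructions.

A point of the untwisted cone has the form $\sum v^j(z)\,z\partial_jJ_Y(\sigma')$, where the $v^j$ are power series. In the resulting identity, fix a monomial in $(Q,\sigma)$ and a degree in $\lambda'$. By homogeneity, its coefficient is rational in $(y,z)$. We may therefore restrict to $p$ and expand at $z=0$. Comparing the exponents of $e^{1/z}$ gives (2). Changes of potential are absorbed in $h$. ∎

**Proposition 3.2.** *If the critical components have analytic potentials, so does $X$. For analytic potentials, (2) is an identity of analytic functions near any point lying on exactly one critical hyperplane, with $\sigma'$ holomorphic across it.*

*Proof.* Choose coordinates $\lambda=(s,\tau)$ with the $\tau$-axis regular, and write $V=\sum V^j\phi_j$. The denominators of the coefficients of $V^j$ are monic in $\tau$. By induction on $\mu\cdot\beta$, change the potential so as to remove their polynomial parts. Then $V^j$ is the sum of its polar parts at the points $\tau_e(s)$ of the critical hyperplanes.

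Suppose that the $\tau_e(s)$ are distinct. Near $\tau_e$, localization identifies $H_T(X)$ with $\bigoplus_YH_T(Y)$. Equation (2) then reads $V=h_e+G_e(h_e)$, where $G_e$ is given by the series $V^Y$.

These series converge on a small circle $|y|=r$ when $(Q,\sigma,h_e)$ is small. Indeed, rescaling this circle to radius one multiplies a coordinate of degree $d$ by $r^{d-1}$, and the coordinates of $\kappa$ of degrees $0$ and $1$ are $O(y^2)$ and $O(y)$.

Denote polar and regular parts by $-$ and $+$. We have
$$V=\sum_eG_e(h_e)^-,\qquad h_e=\sum_{f\ne e}G_f(h_f)^--G_e(h_e)^+.$$
The second system has a unique formal solution. Consider it in the Banach space of absolutely convergent series in $(y,Q,\sigma)$. For small $Q$ it is a contraction, because $G_e$ and its derivative tend to zero with $Q$. Hence $h_e$ and $V$ converge.

The excluded values of $s$ form finitely many hyperplanes. Every $s$ is the centre of arbitrarily small polydiscs whose distinguished boundary avoids them. The maximum principle, applied to each coefficient, gives condition 1 at every regular $\lambda$.

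For any convergent $V$, solve $V=h_e+G_e(h_e)$ on $|y|=r$ by the implicit function theorem. By Lemma 3.1, the solution extends to the disc. This proves the last assertion.

The map $\sigma\mapsto(\sigma'_Y)_Y$ is a local isomorphism. By (2), the $x_j$ therefore span the product of the algebras of the $Y$, and this product contains $z_\xi$ and $\partial_\ell u$. So condition 2 holds outside codimension two.

Finally, take a polydisc in $s$ as above. The union of its distinguished boundary times $\{|\tau|\le R\}$ and of the polydisc times $\{|\tau|=R\}$ is compact. For large $R$, it avoids the intersections of critical hyperplanes. Cauchy's formula in $\tau$ gives the extension to the interior, and scaling gives it on any bounded set. ∎

### 3.3. The configuration

Fix an analytic potential. Let $P$ be the space of $x=(\lambda,\sigma,\ell)$, with $\lambda$ in a bounded polydisc, $\sigma$ in a small polydisc, and $\ell+L\mu$ in a bounded ball. The real number $L$ is always chosen last and very large. We enlarge the bounded sets when necessary.

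Condition 2 gives a holomorphic family of commutative algebras $\mathcal R_x$ of dimension $n$ over $P$. By Euler's identity, it contains the element $c=u-\lambda\partial_\lambda u$.

A *label* at $x$ is a pair $a=(\varepsilon,\zeta)$, where $\varepsilon$ is a character of $\mathcal R_x$ and $\zeta\in M_{\mathbb C}$ satisfies $e^{\zeta(\xi)}=\varepsilon(z_\xi)$. Put
$$Z_a=\varepsilon(c)+\zeta(\lambda).$$
The group $M$ acts freely on labels, with $Z_{a+\chi}=Z_a+2\pi i\chi(\lambda)$.

Let $\mathcal B$ be the locus where $\mathcal R_x$ is not semisimple. Outside $\mathcal B$, there are $n$ orbits of labels. The $Z_a$ are the analytic continuations of the functions $Z(p,\chi)=u_p+2\pi i\chi(\lambda)$. At fixed $\ell$,
$$dZ_a=\zeta(d\lambda)+\sum\varepsilon(x_j)\,d\sigma^j. \tag{3}$$
In particular, outside $\mathcal B$, representatives of the $n$ orbits give local coordinates on the space of $\sigma$.

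**Lemma 3.3.** *The locus $\mathcal B$ contains no fibre of the projection to $(\lambda,\ell)$.*

*Proof.* Locally choose a logarithm $\log z_\xi=\sum v^jx_j$. By (3), the vector field $\partial_\xi-\sum v^j\partial_{\sigma^j}$ annihilates suitable representatives $Z_a$. Its flow thus preserves the algebra structure on the tangent spaces in $\sigma$, and hence $\mathcal B$. The same applies to the directions of $\ell$. If $\mathcal B$ contained a fibre, it would have interior points. ∎

### 3.4. Symmetric parameters

In the setting of Theorem 2.2, $\Gamma$ permutes the fixed points and the tangent weights. So it acts on $H_T(X)$ through a finite group. It preserves the Gromov–Witten invariants, which are defined algebraically. Choose $\mu$ and the span of the $\phi_j$ invariant.

**Proposition 3.4.** *In this setting, if $X$ has an analytic potential, it has a $\Gamma$-equivariant one. For invariant $\ell$, there is then an invariant $\sigma$ with $(0,\sigma,\ell)\notin\mathcal B$.*

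*Proof.* Two analytic potentials differ by a convergent substitution. This follows from the implicit function theorem at regular $\lambda$, and from the maximum principle elsewhere. Regard $\sigma$ as a function of the original Gromov–Witten parameter, and average its $\Gamma$-conjugates. The average is an equivariant coordinate, convergent in $\sigma$. This proves the first assertion.

The flow of Lemma 3.3 in the direction $\xi_0$ can be chosen equivariant. It therefore suffices to prove the second assertion at $\lambda_0=\xi_0$ instead of $0$.

*Local coordinates.* Near $\lambda_0$, the algebra $\mathcal R$ is a product of deformations of the rings $H_T(Y)$, where $Y$ runs over the toric components of $X^{\xi_0}$. Fix an invariant scalar product on $N_{\mathbb Q}$. Let $N_Y$ be the orthogonal complement of the kernel of the action on $Y$.

Let $v\in N_Y$ be the ray generator of a toric divisor $D_v\subset Y$. The vector $(\exp(-\partial_vu_p))_{p\in Y}$ belongs to the factor attached to $Y$. This follows as in Proposition 3.2: the critical components inside $Y$ are points and lines, whose tangent weights are integral on $v$.

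Divide this vector by the common value of $e^{-\ell_p(v)}$ for $p\in D_v$, and let $(Q,\sigma)\to0$. By (1), the limit is the direct image of a unit on $D_v$, that is, $[D_v]$ times a unit. (Compare the toric Seidel elements in [I2].)

Let $\mathfrak m$ be the ideal of $\lambda_0$. These limits, together with the linear forms vanishing on $N_Y$, generate $H_T(Y)/\mathfrak m^2H_T(Y)$. Generation is an open condition. Hence, over $\lambda\in\lambda_0+N_{Y,\mathbb C}$, the functions $\zeta|_{N_Y}$ and $\sigma$ locally embed the spectrum of our factor in a smooth space of the same dimension. So they are local coordinates.

Put $W=Z-\zeta(\lambda-\lambda_0)$. By (3),
$$dW=-(\lambda-\lambda_0)\,d\zeta+\sum x_j\,d\sigma^j.$$
Thus the local algebra of a character $\varepsilon$ over $\lambda_0$ is the Jacobian algebra of $W$ as a function of $\zeta$.

*Nondegeneracy.* The stabilizer $\Gamma_0$ of $\varepsilon$ preserves $W$. It acts on the centred coordinates $\zeta$ through a real representation. Take $\sigma$ general among invariant parameters. Then $\varepsilon$ continues holomorphically in the invariant directions, and the Hessian $H$ has constant rank.

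Let $f(\zeta)$ be $\Gamma_0$-invariant. Modulo the Jacobian ideal, it is the derivative of $W$ in a $\Gamma$-invariant direction of $\sigma$. After an equivariant change of coordinates depending on the deformation parameter, it is exactly this derivative. The velocity $v$ of the critical point is invariant, and
$$Hv+df=0,\qquad \bigl(d^2f+d^3W(v)\bigr)\big|_{\ker H}=0.$$
The second equation expresses the constancy of the rank.

Linear functions $f$ show that $\ker H$ has no nonzero invariant vector. For quadratic $f$, we then get $v=0$ and $f|_{\ker H}=0$. But the whole space and its quotient by $\ker H$ both carry invariant nondegenerate quadratic forms. By complete reducibility, $\ker H$ carries one too. Hence $\ker H=0$. ∎

## 4. Frames and their mutations

In §§4–6, the torus has rank one or two. Two labels are *aligned* if their values $Z$ have the same imaginary part. They *collide* if their values are equal. For labels in distinct orbits, these conditions define the *walls* and the *collision hypersurfaces* of $P$. Let $\Delta$ be the union of the latter; it contains $\mathcal B$.

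### 4.1. Definition and continuation

**Definition.** A *frame* at $x\notin\mathcal B$ is a set of exceptional objects $E_a$, indexed by the labels and generating $D$, such that $E_{a+\chi}=E_a\langle\chi\rangle$ and
$$a\ne b,\quad \operatorname{Hom}^\bullet(E_a,E_b)\ne0\quad\Longrightarrow\quad \operatorname{Im}Z_a<\operatorname{Im}Z_b. \tag{4}$$

Call $a$ and $b$ *linked* if there is a nonzero graded morphism between their objects in either direction. Since $X$ is proper, each label is linked to finitely many others. So a frame remains a frame at nearby points. At $\lambda=0$, a frame gives a full exceptional collection of $X$.

A *family* on an open subset of $P$ is a locally constant choice of frames outside a locally finite union of walls, subject to the following rule. When we cross a general point of a wall, with $a,b$ aligned and $\operatorname{Re}Z_a<\operatorname{Re}Z_b$, the object $E_b$ is kept and $E_a$ is mutated through it. On a connected set, one frame determines the family.

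**Lemma 4.1.** *Let $x(t)$, $0\le t\le1$, be an analytic arc along which $\lambda$ stays in a fixed open real ray. Suppose that no two labels in distinct orbits have identically equal real parts, or identically equal imaginary parts. Let a family be given near $x([0,1))$.*

*(i) If the ray is rational, if $x(1)\notin\Delta$, and if at most one pair of orbits is aligned at $x(1)$, then the family extends near $x(1)$.*

*(ii) If the ray is irrational, the family extends near $x(1)$, possibly with monodromy around the collision hypersurfaces through that point.*

*Proof.* We first show that the frame is eventually constant. For a rational ray, only finitely many walls occur. Suppose the ray irrational. Real parts are constant on orbits, and for $t$ near $1$ they are distinct and in a fixed order. By induction, assume that the objects to the right of $a$ are constant after time $t_1$.

If $t_1$ is close to $1$, the labels which $a$ later meets on its right have limiting imaginary parts in a very short interval. Two of them can then be linked only if they are aligned at $x(1)$. A class of aligned labels has at most $n$ elements. A label changes $E_a$ only if it is linked to $E_a(t_1)$, or is equal or linked to a label that has already done so. Hence finitely many labels act, each finitely often by analyticity.

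We obtain a frame satisfying (4) at $x(1)$ with weak inequalities. Group the labels aligned at $x(1)$ into blocks. Morphisms between distinct blocks go strictly upwards. In case (ii) the blocks are finite, and we let the braid groups act on them.

In case (i), a block with two orbits consists of labels $a+m\chi$ and $b+m\chi$, where $\chi$ vanishes on the ray and $a$ is to the left of $b$. Within each of these two subfamilies, the objects are mutually orthogonal. At a nearby point, mutate $E_a$ through those linked $E_{b+m\chi}$ which have changed side.

If $\chi(\operatorname{Re}\lambda)\ne0$, this is a succession of ordinary crossings. Otherwise it is either the identity or the mutation of one whole subfamily through the other. In both cases (4) holds within the block. Only finitely many objects occur up to twist, so (4) persists between blocks. ∎

### 4.2. Non-real parameters

Let $T$ have rank two. Call $x$ *non-real* if the numbers $\chi(\lambda)$ form a lattice in $\mathbb C$. The set of values $Z_a$ is then discrete, and it moves by isotopy outside $\Delta$.

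An *admissible system* on an open set of non-real parameters assigns to each $x\notin\Delta$ an isomorphism class of local systems of sets on $\mathbb C\setminus\{Z_a\}$. This class must be constant under isotopy. It must also be *tame* at general points of $\Delta$, in the following sense. Take a small disc around a cluster of colliding values, with a base point on its boundary. The braid described by the cluster, as $x$ goes around $\Delta$, must fix the monodromy representation of this punctured disc.

**Lemma 4.2.** *A family determines an admissible system on the non-real part of its domain. For a multivalued family as in Lemma 4.1(ii), tameness along a collision hypersurface implies that the monodromy around it is trivial.*

*Proof.* Let $i$ be the zero section of $\omega_X$, and put $d=\dim X>0$. We have
$$\operatorname{Hom}^\bullet(i_*E,i_*F)=\operatorname{Hom}^\bullet(E,F)\oplus\operatorname{Hom}^\bullet(F,E)^\vee[-d-1].$$
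So $i_*E_a$ is spherical. Its twist $t_a$ permutes the set $\Omega$ of isomorphism classes in the category generated by $i_*D$. Unlinked twists commute, and mutation corresponds to conjugation [ST].

The permutation $t_a$ determines $E_a$. Indeed, suppose that it is also the twist by $i_*E'$. Then it sends $i_*E'$ to $i_*E'[-d]$. The map $i_*E'\to i_*E'[-d]$ in the defining triangle vanishes, so $i_*E'$ is a shift of $i_*E_a$.

Draw a horizontal cut to the left from each $Z_a$, and apply $t_a$ when a path crosses it downwards. Where the frame is constant, any finite set of labels thus defines a local system on the space of pairs $(x,u)$, outside the graphs $u=Z_a$. The same holds across a general point of a wall, if the finite set contains each aligned pair entirely or not at all.

We claim that the transport of a given object along a given path stabilizes as the finite set grows. The object is generated by finitely many $i_*E_b$. A new label acts only if it is linked to one of these or to a label that has already acted. Across a wall, we count an aligned pair as one label.

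Linked cuts are a definite distance apart. The $j$-th label in a chain of links has size $O(j)$, so its cut moves with speed $O(j)$. The $j$-th step of the chain therefore takes time at least $c/j$, for some $c>0$. The harmonic series diverges, so chains have bounded length. This proves the claim. The limit is a local system, constant under isotopy.

At a general point of $\Delta$, only labels in the same cluster are aligned. The other cuts through a small disc around the cluster are unlinked with it. The local monodromies are therefore simultaneously conjugate to the twists of the cluster. As twists determine objects, the braid fixes the monodromies exactly when it fixes the frame. ∎

## 5. Frames on the boundary

### 5.1. The window family

Fix a large constant $C$. Let $\mathcal W\subset P$ be the region where every tangent weight satisfies
$$|\alpha(\lambda)|>L^{-3},\qquad |\operatorname{Im}\alpha(\lambda)|<C|\operatorname{Re}\alpha(\lambda)|.$$
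In rank two, we also keep $\lambda$ a fixed distance from $0$. By homogeneity and (2), $V$ is exponentially small in $L$ on $\mathcal W$. The labels there are the pairs $(p,\chi)$.

Put $\xi=\operatorname{Re}\lambda$. For $a=(p,\chi_0)$, we want $E_a$ to be the structure sheaf of the cell of $p$, twisted by $\chi_0$, outside the cells below $p$. Its weights $\chi$ at each $q\ne p$ should satisfy
$$0<\operatorname{Im}\bigl(Z(q,\chi)-Z_a\bigr)<2\pi\eta_q. \tag{5}$$
For $\xi$ of rational direction and general $\sigma$, §1.3 provides these objects, and they form a frame.

**Lemma 5.1.** *Let $T$ have rank two, and let $\nu\in N_{\mathbb R}$ be independent of $\xi$. Suppose that $E|_q\neq0$, and that its $\xi$-weights span an interval of length less than $\eta_q$. Then there are an invariant curve of weight $\alpha$ joining $q$ to a point $q'$ above it, and weights $\chi$ of $E$ at $q$ and $\chi'$ of $E$ at $q'$, such that:*

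- *$\chi-\chi'$ is proportional to $\alpha$;*
- *$\chi$ minimizes $\nu-\frac{\alpha(\nu)}{\alpha(\xi)}\xi$ among the weights at $q$.*

*Proof.* Group the conormal weights at $q$ by direction, with sums $\alpha_e$. Each direction gives a face of the convex hull of the weights of $E|_q$, on which the stated functional is minimal. The projections of these faces by $\xi$ have disjoint interiors. Since $\sum\alpha_e(\xi)=\eta_q$, one of them has length less than $\alpha_e(\xi)$.

Let $S$ and $Y\ni q$ be the corresponding subtorus and critical component. Let $F$ be the summand of $E|_Y$ whose $S$-weight is that of this face. Restrict $F$ to the repelling cell of $q$ in $Y$. By Theorem 1.1, a nonzero complex supported at $q$ would have weights spanning at least $\alpha_e(\xi)$. So the support of $F$ contains another point of the cell, and hence the other end $q'$ of its orbit. ∎

**Proposition 5.2.** *Condition (5) defines a family on $\mathcal W$. We call it the window family.*

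*Proof.* Apply Lemma 5.1 with $\pm\nu$, by induction on the cells. It bounds $\chi-\chi_0$ for all weights of $E_a$, locally uniformly in $x$. In rank one this bound is immediate. So only finitely many inequalities (5) matter locally, and the objects are locally constant outside the corresponding walls. Condition (4) follows by density. It remains strict because $\operatorname{Im}(Z_a-Z_b)$ has no local extremum.

Consider a general point of a wall, with $a=(p,\chi_0)$ and $b=(q,\chi)$ aligned. We may assume that $p$ is not below $q$. Then $E_b$ vanishes at $p$ and does not change. By semiorthogonality, the pairs on the two sides generate the same subcategory. Hence $E_a$ is replaced by its mutation.

It remains to prove that $\operatorname{Re}Z_a<\operatorname{Re}Z_b$ whenever $E_a$ changes. In that case, $E_a$ has a weight at $q$ at one end of the interval (5). This weight is at bounded distance from $\chi$.

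Suppose that the rank is two. Let $m(r)$ be the minimum of $\operatorname{Re}Z(r,\cdot)$ on the weights of $E_a$ at $r$. Apply Lemma 5.1 at $r\neq p$, with $\nu=-\operatorname{Im}\lambda$, and orient $\alpha$ so that $\operatorname{Re}\alpha>0$. The real linear form
$$f(Z)=\operatorname{Re}Z+\frac{\operatorname{Im}\alpha}{\operatorname{Re}\alpha}\operatorname{Im}Z$$
vanishes on $i\alpha$ and satisfies $f(\alpha)\ge|\alpha|$. On the numbers $Z(r,\cdot)-Z_a$ in question, it differs from the real part by $O(1)$. Formula (1) then gives, for some $c>0$,
$$m(r)\ge m(r')+cL|\alpha(\lambda)|-O(1).$$
Iterating leads from $q$ to $p$. If one of the weights met on the way exceeds a small fixed constant in modulus, we are done.

Otherwise these weights are all proportional. Then $p$ and $q$ lie in one critical component $Y$, and $\lambda$ is close to its hyperplane $y=0$. Outside the cells below $Y$, the object $E_a$ is the direct image of the pull-back of the analogous object of $Y$, by uniqueness in Theorem 1.1. Hence $\chi-\chi_0$ is a multiple of $y$. In rank one this is automatic. Choosing the sign of $y$ so that $\operatorname{Re}y>0$, we get
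$$Z_b-Z_a=y\,(dL+O(\log L)+it),\qquad d>0,\quad t\in\mathbb R.$$
Both factors have positive real part and their product is real. So it is positive. ∎

### 5.2. Good varieties

**Definition.** A $\mathbb G_m$-variety with an analytic potential, with equivariant parameter $y$, is *good* if the following holds for every $\mu$, for all choices of bounded sets, for small $\sigma$ and for large $L$. The window family extends to a family on $\{\operatorname{Re}y\ne0\}$, and near every point of $\{y=0\}$ at which the $n$ values have distinct imaginary parts.

**Lemma 5.3.** *Points and projective lines are good.*

*Proof.* Only the line requires an argument. An action of weight $m$ gives $|m|$ orthogonal copies of the case of weight one, so we use the example of §3.1. By scaling, take $y=1$. Put $Q=-1/(4\cosh^2\psi)$, with $\log Q=\pi i-2\psi+o(1)$ for large $\psi$. Then
$$u_0-u_\infty=2(\tanh\psi-\psi).$$
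The roots of $\tanh\psi=\psi$ are purely imaginary. So all collisions in the $\log Q$-plane lie on the half-lines $Q\le-1/4$, whose complement is simply connected. After tensoring with $\mathcal O(1)$, it suffices to match the two sides of the half-line with $\operatorname{Im}\log Q=\pi$.

Near $\psi=0$, the objects attached to $(u_0,u_\infty)$ are as follows.

| $\arg\psi$ | objects |
|---|---|
| $(-2\pi/3,-\pi/3)$ | $(\mathcal O(-\infty),\mathcal O)$ |
| $(-\pi/3,0)$ | $(\mathcal O(-\infty),\mathcal O_\infty)$ |
| $(0,\pi/3)$ | $(\mathcal O,\mathcal O_\infty)$ |
| $(\pi/3,2\pi/3)$ | $(\mathcal O,\mathcal O(-\infty))$ |

The middle rows are the window frames on the two sides of the wall $\psi>0$. The outer rows follow from the crossing rule. They agree with each other, because $\psi\mapsto-\psi$ exchanges the labels. Along the half-line we have $\psi=it$, with $0<t<\pi/2$ and $\tan t>t$. So the last row remains a frame there, and the two sides match.

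As $y\to0^+$, this frame attaches $\mathcal O$ to $U$ and $\mathcal O(-\infty)$ to $-U+\pi iy$. The function $U$ is even near $y=0$. By symmetry, for $y\to0^-$ we find $\mathcal O$ at $U$ and $\mathcal O(-[0])$ at $-U-\pi iy$. These frames coincide, since $\mathcal O(-[0])\langle1\rangle=\mathcal O(-\infty)$. ∎

### 5.3. Crossing a critical hyperplane

From now until the end of §6, $T$ has rank two and the critical components are good. In (2), we absorb the coordinate $\sigma'^0$ in $w_Y$.

Let $x_0$ lie on a critical hyperplane $y=0$, with $\lambda_0\in e^{i\theta}N_{\mathbb R}$ fixed and nonzero, and with $\theta$ small. Complete $y$ to a basis $(\chi_1,y)$ of $M$ such that $\operatorname{Re}\chi_1(\lambda_0)>0$. Put
$$v_Y=\frac{\operatorname{Im}w_Y(x_0)}{2\pi\operatorname{Re}\chi_1(\lambda_0)}.$$

**Lemma 5.4.** *Suppose that $\sigma$ is general. Suppose also that, for components on which $\mu$ has different $S$-weights, the $v_Y$ are separated modulo $\mathbb Z$ by a constant independent of $L$. Then, within distance $O(L^{-2})$ of $x_0$, the window family extends to the cones $|\operatorname{Im}y|<C|\operatorname{Re}y|$ and to a neighbourhood of $x_0$.*

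*Proof.* By (2), a label of $X$ consists of a component $Y$, a label $a$ of $Y$ and an integer $j$. Attach to it $\Phi(F_a\langle j\chi_1\rangle)$, where $F_a$ belongs to the family of $Y$ and $\Phi$ is defined by the numbers $v_Y$. Components with equal $\mu$-weight are incomparable, so coincidences between their $v_Y$ do not matter. The crossing rule and condition (4) within one block $(Y,j)$ are inherited from $Y$. We need two estimates to compare different blocks.

First, every weight $m$ of $F_a$ satisfies
$$|2\pi m\operatorname{Re}y-\operatorname{Im}Z_a^Y|=O(L^{-1}). \tag{6}$$
On a circle $|y|=\text{const}\cdot L^{-2}$, the eigenvalues of $c$ are $O(L^{-2})$ by (1). By the maximum principle, the same holds inside. Since $\partial_y(Z_a^Y/y)=-\varepsilon(c)/y^2$, the numbers $\operatorname{Im}Z_a^Y/\operatorname{Re}y$ move by at most $O(L^{-2}/|y|)$ along a radius. The two filtrations of $D^b_{\mathbb G_m}(Y)$ given by lower and upper bounds on these numbers move by no more, because a crossing preserves the subcategory generated by the aligned pair. On the circle, they are within $O(L)$ of the filtrations by weights. This proves (6).

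Second, after tensoring with a line bundle of size $O(L)$, only finitely many systems of integer windows occur in the definition of $\Phi$. Decompose objects of $Y$ along one fixed frame. It follows that $\Phi$ changes weights by $O(L)$. It also follows that $\operatorname{Hom}^\bullet(\Phi F,\Phi F')\neq0$ forces the ranges of weights of $F$ and $F'$ to be within $O(L)$ of each other.

The functors $\Phi$ are unchanged by a small fixed perturbation of the $v_Y$. So a nonzero morphism between distinct blocks increases $j+v_Y$ by a definite amount. By the two estimates, the corresponding difference of $\operatorname{Im}Z$ equals this increase times $2\pi\operatorname{Re}\chi_1(\lambda_0)$, up to $O(L^{-1})$. This proves (4).

The same estimates give (5) when $|y|>L^{-3}$, where $F_a$ is a window object. So the new family agrees there with the window family. ∎

## 6. Propagation

### 6.1. Slices

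Choose coordinates $\lambda=(s,\tau)$ with the $\tau$-axis regular, and a large radius $R$. A *slice* is a polynomial map to $P$ of the form
$$(t,\tau)\longmapsto\bigl(s(t),\tau,\sigma(t,\tau),\ell(t,\tau)\bigr),\qquad 0\le t\le1,\quad|\tau|\le R,$$
holomorphic in $\tau$, with $0<s(t)\le1$. Its *real points* are those with $\tau$ real. A *solution* consists of a family near the real points and an admissible system near the other points, which agree where they meet.

We first construct a solution on one disc with $s=1$ and $(\sigma,\ell)$ constant. Fix a small angle $\theta>0$, and then take $C$ large. Adding $it\mu$ to $\ell$ moves $v_Y$ at a speed proportional to the $S$-weight of $\mu$ on $Y$, up to an exponentially small error. So we can choose $(\sigma,\ell)$ such that Lemma 5.4 applies at all critical points of the disc, and also of its rotation by $\theta$.

The resulting families give two admissible systems on the upper half-disc. Each is defined outside thin truncated cones, vertical for one and tilted for the other. These cones are disjoint and do not reach the real axis. The two domains thus cover the half-disc and have connected intersection. The systems agree near a real point far from the critical points, since the whole rotation stays in $\mathcal W$ there. They therefore glue. The lower half-disc is treated in the same way.

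We consider only slices starting very close to this disc. On the side $|\tau|=R$, rotation by $-\arg\tau$ carries the slice into $\mathcal W$. This extends the solution along the side. Agreement at $\tau=R$ is immediate, and it spreads to the initial circle and to $\tau=-R$ by connectedness.

A slice is *generic* if it has the following properties.

1. At each of its points in $\Delta$, the collision hypersurfaces through that point form one smooth germ. The clusters are constant along this germ, and it is transverse to the disc.
2. Only countably many real points lie in $\Delta$. At a real point of rational direction, distinct orbits do not collide and at most one pair of them is aligned.
3. The real arcs of constant direction satisfy the hypothesis of Lemma 4.1.

Generic slices are dense. Indeed, by (3) and Lemma 3.3, the $n$ values vary independently with general $\sigma$ at each $(\lambda,\ell)$. The events excluded by 1 have real codimension at least four in the space of first jets, whereas a slice has dimension three. Collisions and double alignments have real codimension two over each $\lambda$. So has the simultaneous vanishing of a real or imaginary difference and its derivative along an arc. Parametric transversality applies to these countably many conditions.

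**Proposition 6.1.** *The solution extends over every generic slice.*

*Proof.* Suppose it is defined for $t<t_0$, and let $x$ be a point at level $t_0$. We extend it near $x$. On the side this is already done.

If $x$ is non-real and outside $\Delta$, use isotopy. If it is non-real and in $\Delta$, transversality shows that it lies on an arc of collisions parametrized by $t$. The system is tame on the part $t<t_0$ of this arc. The local braids are constant along the arc, so the system extends and remains tame.

If $x$ is real, apply Lemma 4.1 to the arc of constant direction ending at $x$. The only possible obstruction is monodromy around $\Delta$ when the direction is irrational. The arc of collisions through $x$ contains non-real points with $t<t_0$. Near them, the system attached to the multivalued family agrees with the given one, by connectedness of the upper or lower part of a neighbourhood. It is therefore tame. By Lemma 4.2, the monodromy is trivial.

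Choose the neighbourhoods to be products of an interval with a disc that is centred on the real axis or disjoint from it. In an intersection of two of them, the real, upper and lower parts are convex, and they meet $\{t<t_0\}$ when nonempty. So the extensions agree. By compactness of the disc, the solution extends to level $t_0$, and beyond it if $t_0<1$. ∎

### 6.2. Passing to the origin

**Proposition 6.2.** *The variety $X$ is good for every regular cocharacter $\xi$. The full exceptional collection obtained at $(0,\sigma,\ell)$ does not depend on $\xi$.*

*Proof.* Take $\xi$ as the $\tau$-axis.

*Absence of monodromy.* In rank one, for $\operatorname{Re}y>0$, walls are locally finite. Frames are transported along paths outside $\Delta$ by the braid group of the cylinder. Rotation reduces the question to $y>0$.

Take a general loop in $\{s=0,\ \tau>0\}$ based at $\tau=R$. By Lemma 4.1(i), $T$-equivariant frames continue along a neighbourhood of it. We may therefore tilt the loop to a nearby irrational direction with $s>0$.

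Keeping this direction fixed, push the loop into $\{\tau=R\}$ by a general analytic homotopy. Each track satisfies the hypothesis of Lemma 4.1 and meets $\Delta$ only at general points. Continue the window family along a track. The only possible obstruction is monodromy at some $x\in\Delta$.

Choose a generic slice containing an arc close to this track and meeting $\Delta$ near $x$. This is possible because an isolated intersection of a holomorphic disc with a hypersurface persists under perturbation. Proposition 6.1 gives tameness at a nearby non-real collision, and Lemma 4.2 removes the obstruction.

So the family extends along every track. These extensions agree by uniqueness, and the loop has trivial monodromy. The case $\operatorname{Re}y<0$ is the same.

*The origin.* Take $x_0=(0,\sigma,\ell)$ with $\sigma$ general. Then the $n$ values have distinct real parts and distinct imaginary parts. Let $\xi'$ be another regular cocharacter, which we may assume has $s>0$. By Lemma 4.1(i), the window family continues along the three rays $\xi,-\xi,\xi'$, arbitrarily close to $x_0$.

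Use a generic slice which stays close to $(\sigma,\ell)$ while $s$ decreases from $1$ to a very small value. It shows that these three continuations belong to one family on a connected set of real parameters near $x_0$.

Number the orbits by decreasing real part. Let $\mathcal A_i$ be the subcategory generated by the first $i$ orbits. On our connected set, the crossing rule changes neither $\mathcal A_i$ nor the image in $D/\mathcal A_{i-1}$ of an object $E_a$ of the $i$-th orbit.

At a general point, split $\mathcal A_{i-1}=\langle\mathcal A^-,\mathcal A^+\rangle$ according to whether $\operatorname{Im}Z$ is smaller or larger than $\operatorname{Im}Z_a$. If $\operatorname{Hom}^\bullet(E,\mathcal A^-)=0$ and $\operatorname{Hom}^\bullet(\mathcal A^+,E')=0$, then
$$\operatorname{Hom}^\bullet_D(E,E')=\operatorname{Hom}^\bullet_{D/\mathcal A_{i-1}}(E,E'). \tag{7}$$
Indeed, the first condition makes the roofs with cone in $\mathcal A^+$ cofinal, and the second shows that they contribute nothing new.

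Apply (7) to $E_a$ and $E_{a+\chi}$, where $\chi(\lambda)\le0$. The result is $k_s$ if $\chi=0$, and zero otherwise. Both $\xi$ and $-\xi$ are available, so this holds in the quotient for every $\chi$.

By induction on $i$, the category $\mathcal A_{i-1}$ is generated by the twists of a non-equivariant exceptional sequence, and so it is admissible. The projection of $E_a$ to its orthogonal is then exceptional in $D^b(X)$. This gives an exceptional collection of length $n$. It is full because equivariant line bundles generate $D^b(X)$.

Reorder it by the imaginary parts at $x_0$, always mutating the object with the smaller real part. We obtain a frame $E'$ valid on a whole neighbourhood of $x_0$. It has the same subcategories $\mathcal A_i$ as $E$, and the same images in the quotients. By (7) and induction on $i$, $E'_a\simeq E_a$ on each of the three rays.

Finally, a frame at $\lambda=0$ remains one as long as the imaginary parts keep their order. So the conclusion extends from general $\sigma$ to all $\sigma$ for which they are distinct. ∎

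## 7. End of the proof of the main theorem

### 7.1. Torus actions

Let $Y$ be a GKM variety of dimension at least two, with a $\mathbb G_m$-action having finitely many fixed points. A maximal torus of its automorphism group containing this action is again GKM. Adding a general cocharacter gives an action of rank two whose critical components are points and lines. By Lemma 5.3 and Propositions 3.2 and 6.2, $Y$ is good.

Now let $X$ be as in Theorem 2.2. Its critical components are good, so it has a $\Gamma$-equivariant analytic potential by Propositions 3.2 and 3.4.

Choose a regular $\xi$, and then a general $\xi'$. For each $g\in\Gamma$, non-proportional tangent weights remain non-proportional on the plane spanned by $g\xi$ and $\xi'$. The corresponding torus thus has the same critical components as $T$. There are finitely many such planes, and Proposition 6.2 applies to each. All the $g\xi$ therefore give the same full exceptional collection $\mathcal E(\sigma,\ell)$. Windows and mutations are natural, so
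$$g\,\mathcal E(\sigma,\ell)=\mathcal E(g\sigma,g\ell).$$

By Proposition 3.4, choose an invariant point $x_0=(0,\sigma_0,\ell)\notin\mathcal B$. After a small rotation, any two of its values $Z_i$ are equal or have distinct imaginary parts. The $Z_i$ are coordinates near $\sigma_0$.

At $\lambda=0$, the collection changes across a wall by the crossing rule. Indeed, for small $y>0$ the mutation splits into finitely many crossings, as in Lemma 4.1(i). Each wall through $x_0$ is divided into two halves by a hyperplane $Z_i=Z_j$. The rule keeps one member of the pair across one half, and the other member across the other half. Since the family is single-valued, both are kept.

Hence $\mathcal E(\sigma,\ell)$ is the same set of objects for all general $\sigma$ near $\sigma_0$. It is therefore permuted by $\Gamma$ up to shift. Normalizing the top nonzero cohomology sheaf of each object to be in degree zero removes the shifts. This proves Theorem 2.2. ∎

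### 7.2. Spherical varieties

In case (a), let $G$ be a Levi subgroup of $\operatorname{Aut}^0(X_{k_s})$ containing the image of the given reductive group. It acts spherically. Choose $T\subset B\subset G$. Every semilinear automorphism, after multiplication by an element of $\operatorname{Aut}^0$, normalizes $G$, $B$ and $T$. Let $\Gamma$ be the group of those which do.

The group $\Gamma$ fixes the sum $\xi_0$ of the positive coroots. By §1.2, Theorem 2.2 applies if $T$ has rank at least two. Otherwise $X_{k_s}$ is a point or a line, and the result is clear. Since $\operatorname{Aut}^0$ fixes each exceptional object, all semilinear automorphisms permute the collection.

In case (b), $X_{k_s}$ is determined by a based root datum together with a subset of the simple roots or a fan; see [BK, Chapter 6] for compactifications. The same data define a complex variety $X'$. The two varieties have the same fixed points, tangent weights, invariant curves and equivariant line bundles. Their critical components are points and lines; see [B2, §3.1] for compactifications.

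After correction by elements of the group, the Galois group acts on these data by diagram automorphisms. These also act on $X'$, and they fix the sum of the positive coroots. We take the potential and the invariant point of §3 from $X'$.

We then carry out §§4–7.1 in $D^b_T(X_{k_s})$. These arguments use only the listed data, mutations, spherical twists and Theorem 1.1. For smooth varieties with a torus action, Theorem 1.1 holds in every characteristic [HL2]. So we again obtain a Galois-stable full exceptional collection.

In both cases, descent (§1.1) completes the proof of Theorem 2.1. ∎
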